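# Complete localization in one and two dimensions for Cauchy disorder and long-range hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a real symmetric operator on $\ell^2(\mathbb Z^d)$, $d\le2$, with $|T_{xy}|\lesssim|x-y|^{-r}$ for some $r>d$. We prove that adding an arbitrarily weak i.i.d. Cauchy potential produces pure point spectrum and dynamical localization at all energies. This covers every fractional Laplacian. For the nearest-neighbour model in the plane it gives exponential dynamical localization, with localization length at most $\exp(C\lambda^{-C})$ at disorder $\lambda$. We deduce that, for a generic single-site density, the planar Anderson model is exponentially and dynamically localized at every positive disorder.

## 1. Introduction

Gebert and Rojas-Molina [GR] prove Lifshitz tails for random diagonal perturbations of Laurent matrices with entries $O(|n|^{-1-\nu})$. Their main example is the fractional Laplacian $(-\Delta)^\alpha$, whose entries in dimension $d$ decay with exponent $r=d+2\alpha$. Lifshitz tails are the usual first step towards localization near a spectral edge. The underlying question is whether these operators are localized at weak disorder. We answer it at all energies for Cauchy disorder.

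### Best previous results

* **Large disorder.** Localization holds in every dimension for $r>d$ by Aizenman–Molchanov [AM]. Refinements are in [DMR, JS2].
* **All disorders, $d=1$.** Jakšić–Molchanov [JM] proved pure point spectrum under hypotheses including $r>8$. Jiang–Shi [JS1] recently proved it for $T_{xy}=|x-y|^{-r}$ with $r>3/2$ and uniformly distributed potentials.
* **All disorders, $d=2$.** Complete localization was predicted in [AALR]. A recent OpenAI preprint [O] proves pure point spectrum for nearest-neighbour hopping and uniform potentials. It states that it does not assert exponential decay of eigenfunctions, dynamical localization, or bounds uniform in energy.

For the fractional model with bounded potentials, [DMR] record the expectation of absolutely continuous spectrum at weak disorder when $d=1$, $\alpha<1/2$, and when $d=2$, $\alpha<1$.

### New results

Let $d\in\{1,2\}$ and let $|\cdot|$ be the maximum norm. Fix $r>d$ and $m\ge0$, and put $h(t)=(1+|t|)^{-r}e^{-m|t|}$. Consider
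$$H=T+U+\lambda\omega\quad\text{on }\ell^2(\mathbb Z^d),\qquad 0<\lambda\le1,$$
where

* $T$ is real symmetric with $|T_{xy}|\le h(x-y)$;
* $U$ is an arbitrary deterministic real potential;
* the $\omega_x$ are i.i.d. with density $1/(\pi(1+t^2))$.

Larger $\lambda$, or a constant in front of $h$, reduces to this case on dividing $H$ by a constant. Write $H_\Lambda$ for the restriction to $\Lambda$, and define the eigenfunction correlator
$$\Gamma_J(x,y)=\sup_{|f|\le1}|\langle\delta_x,f(H)1_J(H)\delta_y\rangle|.$$

**Theorem 1.** *Let $d/r<s<1$. There is $C=C(r,m,s)$ such that the following holds with*
$$\xi=C\lambda^{-C}\quad(d=1),\qquad \xi=\exp(C\lambda^{-C})\quad(d=2).$$
*For all $x,y$, all finite $\Lambda\ni x,y$, all $E\in\mathbb R$ and all bounded open intervals $J$,*
$$\mathbb E\,|(H_\Lambda-E)^{-1}(x,y)|^s\le C\lambda^{-s}\,h\Big(\frac{x-y}\xi\Big)^s,\qquad 
\mathbb E\,\Gamma_J(x,y)\le \frac{C|J|}{\lambda}\,h\Big(\frac{x-y}\xi\Big)^s.\tag{1}$$

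**Corollary 2.** *Almost surely $H$ has pure point spectrum, and an orthonormal eigenbasis satisfying $\sum_y|y|^q|\psi(y)|<\infty$ for all $0\le q<r-d$. For these $q$,*
$$\mathbb E\sup_t\sum_y|y|^q\,|\langle\delta_y,e^{-itH}1_J(H)\delta_0\rangle|^2<\infty .$$
*If $m>0$, in particular for finite-range $T$, this holds for all $q\ge0$, and $|\psi(y)|\le C_\psi e^{-sm|y|/\xi}$.*

Since $U$ is arbitrary, these statements hold for any single-site law convolved with an arbitrarily narrow Cauchy law. For finite-range hopping we can go beyond such laws. Let $\mathcal P_b$ be the complete metric space of probability densities bounded by $b$, with the $L^1$ metric.

**Theorem 3.** *Let $d\le2$ and let $T$ be bounded, real symmetric and of finite range. Let $V$ be i.i.d. with density $\varrho$. For each $\lambda_0>0$ there is an open dense set of $\varrho\in\mathcal P_b$ such that, for every $\lambda\ge\lambda_0$, the operator $T+\lambda V$ satisfies*
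$$\mathbb E\,\Gamma_J(x,y)\le C|J|e^{-c|x-y|},$$
*with $C,c>0$ independent of $J,x,y$. Hence, for a dense $G_\delta$ of densities, such a bound holds for every $\lambda>0$.*

To my knowledge, none of the following was known at arbitrary disorder for any single-site law:

* exponential or dynamical localization at all energies in $d=2$, or an upper bound on the localization length there;
* localization at all energies for power-law hopping in $d=2$;
* localization at all energies for $1<r\le3/2$ in $d=1$.

The condition $r>d$ and the decay exponent $sr$ are those known at large disorder [DMR].

The theorems do not cover the uniform law or complex hopping. The exponent $C$ in $\xi$ is far from the predicted one.

### Method and credit

We replace each unrevealed potential by an absorbing *port* and regard the squared scattering amplitudes between ports as an electrical network. Revealing one Cauchy variable lowers the Dirichlet energy of the network on average. This framework, this monotonicity and a form of Lemma 11 appear in [O, §3]. They go back physically to Büttiker's probes and their relation to phase averaging [PSFB]. The initial network also appears in [S]. Everything we use from this framework is proved below.

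The new ingredients are:

1. a polynomial lower bound on the energy lost by revealing a cube (Section 3);
2. an adaptive order of revealing that collects this loss at every scale (Section 4);
3. an inequality of Simon–Lieb type without volume factors, valid for all $r>d$ (Section 5).

Throughout, $\|\cdot\|_2$ is the Hilbert–Schmidt norm, $Q_L(v)=\{x:|x-v|\le L\}$ and $Q_L=Q_L(0)$. In Sections 2–6, constants $C,c>0$ depend only on $r,m,s$.

## 2. Ports and networks

Fix a finite $\Lambda$ and $E\in\mathbb R$, and let $K=\lambda^{-1}(T+U-E)_\Lambda$. For $A\subset\Lambda$ put
$$G^A=(K+\omega1_{\Lambda\setminus A}-i1_A)^{-1},\qquad S^A=1+2i\,(G^A)_{AA}.$$
All these inverses exist almost surely. Indeed, a null vector must vanish on $A$, and is then a null vector of $K+\omega$. Since $G-G^*=2iG^*1_AG$ for $G=G^A$, the matrix $S^A$ is unitary. It is also symmetric.

Sites of $A$ are *open*, and $S=S^A$ is the *state*. It does not depend on the variables at open sites. The phases $w_x=(\omega_x+i)/(\omega_x-i)$ are independent and uniform on the circle. If we *close* $Z\subset A$, leaving $A'=A\setminus Z$, the resolvent identity gives
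$$S^{A'}=S_{A'A'}+S_{A'Z}\,(W_Z^{-1}-S_{ZZ})^{-1}S_{ZA'},\qquad W_Z=\operatorname{diag}(w_z)_{z\in Z}.\tag{2}$$

A *strategy* closes sites one at a time. Its choices, including when to stop, depend only on variables already revealed and on independent auxiliary randomness. Given the past, the phases at open sites remain independent and uniform. Primes denote quantities after closing.

Put $R_{xy}=|S_{xy}|^2$ for distinct open $x,y$, and $R_{xy}=0$ otherwise. For real $\phi$ define
$$\gamma_z=\sum_yR_{zy},\qquad (\mathcal L\phi)_z=\sum_yR_{zy}(\phi_y-\phi_z),\qquad \mathcal E(\phi)=\tfrac12\sum_{x,y}R_{xy}(\phi_x-\phi_y)^2,$$
and let $\gamma(Z)=\sum_{z\in Z}\gamma_z$.

### Closing one site

If $\gamma_z=0$, closing $z$ changes no other entry. Otherwise let $\sigma=S_{zz}$, so that $\gamma_z=1-|\sigma|^2$. Let $\check S$ be $S$ with row and column $z$ deleted, and let $u=(S_{yz}/\sqrt{\gamma_z})_{y\ne z}$, a unit vector. Then (2) reads
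$$S'=\check S+\eta\,uu^{\mathsf T}=P+\zeta\,uu^{\mathsf T},\tag{3}$$
where
$$\zeta=\frac{w_z-\bar\sigma}{1-\sigma w_z},\qquad \eta=\zeta+\bar\sigma,\qquad P=\check S+\bar\sigma uu^{\mathsf T}.$$
The identity $S\bar S=1$ gives $P\bar u=0$, and symmetry then gives $P^*u=0$. The matrix $S'$ is unitary for every $|\zeta|=1$, so $\|P\|\le1$.

The variable $\zeta$ has density $\gamma_z/|\zeta+\bar\sigma|^2\ge\gamma_z/4$ with respect to the uniform probability measure on the circle. Also $|\eta|\le2$, $\mathbb E\eta=0$ and $\mathbb E|\eta|^2=\gamma_z$. Therefore, for distinct $x,y\ne z$,
$$\mathbb ER'_{xy}=R_{xy}+\frac{R_{xz}R_{zy}}{\gamma_z},\qquad 
\mathbb E\gamma'_y=\gamma_y-\frac{R_{yz}^2}{\gamma_z},\qquad 
\mathbb E\mathcal E'(\phi)=\mathcal E(\phi)-\frac{(\mathcal L\phi)_z^2}{\gamma_z}.\tag{4}$$

**Lemma 4.**

*(a) Along any strategy, $\mathcal E(\phi)$ and each $\gamma_y$ are supermartingales.*

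*(b) Close all open sites of a set $B$. For $x,y\notin B$, the numbers $\delta R_{xy}=\mathbb ER'_{xy}-R_{xy}$ are nonnegative, and $\sum_{x\notin B}\delta R_{xy}\le\sum_{x\in B}R_{xy}$.*

*(c) If $|\chi|\le1$, then after any strategy $\mathbb E[\mathcal E'(\chi)^2]\le\mathcal E(\chi)^2+64\,\mathcal E(\chi)$.*

*Proof.* Parts (a) and (b) follow from (4); the last inequality in (b) is $\mathbb E\gamma_y'\le\gamma_y$.

For (c), consider one closing. Put $\psi=\chi-\chi_z$ and $e=\sum_yR_{zy}\psi_y^2$, and view functions as diagonal matrices. By (3),
$$\mathcal E'(\chi)=\operatorname{Tr}\psi^2-\operatorname{Tr}(\psi S'\psi S'^*)=\text{const}-2\operatorname{Re}\big(\bar\zeta\,u^*\psi P\psi\bar u\big).$$
Since $|u^*\psi P\psi\bar u|\le e/\gamma_z$, the variance is at most $4e^2/\gamma_z$. Moreover $e=(\mathcal L\chi^2)_z-2\chi_z(\mathcal L\chi)_z$. Thus
$$\operatorname{Var}\mathcal E'(\chi)\le\big(8(\mathcal L\chi^2)_z^2+32(\mathcal L\chi)_z^2\big)/\gamma_z .$$
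By (4), $\mathcal E(\chi)^2+8\mathcal E(\chi^2)+32\mathcal E(\chi)$ is a supermartingale. Finally, $\mathcal E(\chi^2)\le4\mathcal E(\chi)$. ∎

## 3. Closing a cube loses a definite amount of energy

Fix a real function $\phi$ and a set $B$. In this section only sites of $B$ are closed. Let $\mathcal V(S)\ge0$ be the expected decrease of $\mathcal E(\phi)$ when, starting from $S$, all open sites of $B$ are closed. Put
$$\kappa_z=\sum_yR_{zy}\big(1+(\phi_y-\phi_z)^2\big)\ge\gamma_z,\qquad\kappa(Z)=\sum_{z\in Z}\kappa_z .$$

**Proposition 5.** *Let $B_0\subset B$, and suppose $|\phi_x-\phi_y|\le1$ for $x,y\in B_0$. Put*
$$\mathcal I=\sum_{x,y\in B_0}R_{xy}(\phi_x-\phi_y)^2,\qquad \vartheta=\sum_{x\in B_0,\;y\notin B}R_{xy}.$$
*If $M\ge200$ and*
$$\mathcal I\ge M^{-1},\qquad\kappa(B_0)\le M,\qquad\vartheta\le M^{-6},\qquad\kappa(B)\le M^9,$$
*then $\mathcal V(S)\ge M^{-231}$.*

The bound does not depend on the number of ports or on how weakly each is coupled. By (4), energy is lost when $\phi$ is not harmonic. We show that at most two favourable closings destroy harmonicity.

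### Tools

Define
$$\|Y\|_*^2=\sum_{x,y}|Y_{xy}|^2\big(1+(\phi_x-\phi_y)^2\big).$$
To compare a later state $S'$ with $S$, extend $S'$ to the index set of $S$. At each newly closed $z$, use zero off-diagonal entries and the diagonal entry $S_{zz}$. The extension is a contraction.

The square roots of $\mathcal I$, $\vartheta$, $\gamma(Z)$ and $\kappa(Z)$ are 1-Lipschitz for $\|\cdot\|_*$. In (3) we have $\|uu^{\mathsf T}\|_*^2\le2\kappa_z/\gamma_z$. So after one closing, for every $\zeta$,
$$\sqrt{\gamma'(Z)}\le\sqrt{\gamma(Z)}+2,\qquad\sqrt{\kappa'(Z)}\le\sqrt{\kappa(Z)}+3\sqrt{\kappa_z/\gamma_z}.\tag{5}$$

**Lemma 6.** *Let $0<\epsilon,\beta\le1$ and $v>0$. Call a state good if $\mathcal V\ge v$. Suppose that every state reachable from $S$ and within $\|\cdot\|_*$-distance $\epsilon$ of $S$, including $S$, has one of the following properties:*

* *it is good;*
* *it has a site $z\in B$ with $\kappa_z>0$ whose closing gives a good state with probability at least $\beta\kappa_z$.*

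*Then $\mathcal V(S)\ge\beta\epsilon^2v/9$.*

*Proof.* Close such sites $z_1,z_2,\dots$ until the state is good or leaves the ball. Let $q$ be the probability of ending at a good state. Let $\Sigma=\sum_n\kappa_{z_n}$, each term evaluated just before the corresponding closing. Then $q\ge\beta\,\mathbb E\Sigma$.

Let $F_n$ be the off-diagonal row and column deleted at step $n$. The final difference $S'-S$ equals $\sum_n\eta_nu_nu_n^{\mathsf T}-\sum_nF_n$, except on the diagonal at closed sites, where it vanishes. The first sum is a martingale whose mean squared norm is at most $2\mathbb E\Sigma$. The $F_n$ have disjoint supports and $\|F_n\|_*^2=2\kappa_{z_n}$. Hence
$$\epsilon^2(1-q)\le\mathbb E\|S'-S\|_*^2\le8\,\mathbb E\Sigma\le8q/\beta .$$
So $q\ge\beta\epsilon^2/9$. By Lemma 4(a), $\mathcal V(S)\ge\mathbb E\mathcal V(S')\ge qv$. ∎

**Lemma 7.** *Let $F(\zeta)=\sum_{|n|\le2}F_n\zeta^n$ take values in a normed space, and let $F_{\max}=\max_{|\zeta|=1}\|F(\zeta)\|$. Then $\|F_n\|\le F_{\max}$ for each $n$. When $z$ is closed, $\|F(\zeta)\|\ge F_{\max}/2$ with probability at least $\gamma_z/200$.*

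*Proof.* The $F_n$ are Fourier coefficients, which gives the first claim. The angular derivative of $F$ therefore has norm at most $6F_{\max}$. So $\|F\|\ge F_{\max}/2$ on an arc of length $1/6$. This arc has probability at least $\gamma_z/(48\pi)$. ∎

Introduce the Hermitian matrix
$$X=S\phi S^*-\phi=[S,\phi]S^*,$$
extended by zero to closed sites. The formula $X=[S,\phi]S^*$ remains true for the extended states above. We have $X_{zz}=(\mathcal L\phi)_z$, and row $z$ of $X$ has squared norm $\kappa_z-\gamma_z$. Define
$$\Phi_1=\sum_{z\in B}|X_{zz}|,\qquad q_z=\sum_{y\in B\setminus\{z\}}|S_{yz}X_{yz}|,\qquad\Phi_2=\sum_{z\in B}q_z .$$

When $z$ is closed, put $a=P\phi\bar u$ and $\langle\phi\rangle=\sum_y|u_y|^2\phi_y$. By (3),
$$X'=X^0+\zeta ua^*+\bar\zeta au^*,\qquad X^0=P\phi P^*+\langle\phi\rangle uu^*-\phi .\tag{6}$$
Since $P^*u=0$,
$$X^0u=(\langle\phi\rangle-\phi)u.\tag{7}$$
Before the closing, $X_{zz}=\gamma_z(\langle\phi\rangle-\phi_z)$, and for $y\neq z$,
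$$X_{yz}=\sqrt{\gamma_z}\,\big(\check S(\phi-\phi_z)\bar u\big)_y=\sqrt{\gamma_z}\,\big(a_y-\bar\sigma u_y(\langle\phi\rangle-\phi_z)\big).$$
Consequently
$$q_z\le|X_{zz}|+\gamma_z\sum_{y\in B}|u_ya_y|.\tag{8}$$

### Proof of Proposition 5

**Step 1. For every state, $2\gamma(B)\,\mathcal V\ge\Phi_1^2$.**

Once $B$ is closed, the values of $\phi$ on $B$ are irrelevant. So for $f$ supported on $B$, Lemma 4(a) gives
$$\mathcal V\ge\mathcal E(\phi)-\mathcal E(\phi+f)\ge2\sum_yf_yX_{yy}-2\sum_y\gamma_yf_y^2 .$$
Take $f_y=t\operatorname{sgn}X_{yy}$ on $B$ and optimize in $t$.

**Step 2. If $N\ge200$, $\Phi_1+\Phi_2\ge1/N$ and $\kappa(B)\le N$, then $\mathcal V\ge N^{-22}$.**

By Step 1 we may assume $\Phi_2\ge1/(2N)$. Let $S'$ be a later state within distance $\epsilon=N^{-3}$ of $S$. From
$$X'-X=[S'-S,\phi]S'^*+[S,\phi](S'-S)^*$$
we get $\|1_B(X'-X)\|_2\le(1+\sqrt N)\epsilon$. By Cauchy–Schwarz,
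$$|\Phi_2'-\Phi_2|\le\epsilon\sqrt N+(\sqrt N+\epsilon)(1+\sqrt N)\epsilon\le5N\epsilon .$$
So every state in the ball has $\Phi_2\ge1/(3N)$ and $\kappa(B)\le2N$.

Consider one such state. If $\Phi_1\ge1/(6N)$, Step 1 gives $\mathcal V\ge N^{-8}$. Otherwise $\Phi_2-\Phi_1\ge1/(6N)\ge N^{-3}\kappa(B)$, so some $z\in B$ satisfies
$$q_z-|X_{zz}|\ge N^{-3}\kappa_z>0 .$$
Since $q_z\le\sqrt{\gamma_z\kappa_z}$, this site has $\gamma_z\ge N^{-6}\kappa_z$.

Close $z$, and apply Lemma 7 to $F=(X'_{yy})_{y\in B}$ in the $\ell^1$ norm. By (6) and (8), $\|F_1\|\ge N^{-3}$. Thus $\Phi_1'\ge N^{-3}/2$ with probability at least $N^{-7}\kappa_z$. By (5), $\gamma'(B)\le3N$, so on this event Step 1 gives $\mathcal V'\ge N^{-8}$.

Lemma 6 with $\beta=N^{-7}$ and $v=N^{-8}$ completes Step 2.

**Step 3. Conclusion.**

Let $S$ satisfy the hypotheses of the proposition, and take $\epsilon=M^{-3}$. Every state within distance $\epsilon$ of $S$ has
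$$\mathcal I\ge1/(2M),\qquad\kappa(B_0)\le2M,\qquad\sqrt\vartheta\le2M^{-3},\qquad\kappa(B)\le2M^9 .$$
Consider one such state. If $\Phi_1\ge1/(4M)$, Step 1 gives $\mathcal V\ge M^{-12}$. Suppose instead that $\Phi_1<1/(4M)$.

For $z\in B_0$ with $\gamma_z>0$, take the corresponding $u$ and $X^0$ and set
$$t_z=\sum_{x,y\in B}|u_x|\,|X^0_{xy}|\,|u_y|,\qquad\vartheta_z=\sum_{y\notin B}R_{zy},\qquad\mathcal I_z=\sum_{x\in B_0}R_{zx}(\phi_x-\phi_z)^2 .$$
Since $\phi$ varies by at most 1 on $B_0$, we have $\mathcal I_z\le\gamma_z$. Using (7), we also have
$$\mathcal I_z\le\gamma_z\sum_{x\in B_0}|u_x|^2|\phi_x-\phi_z|
\le|X_{zz}|+\gamma_z\sum_{x\in B_0}|u_x|\,|(X^0u)_x|
\le|X_{zz}|+\gamma_zt_z+\|1_{B_0}X^0\|_2\sqrt{\gamma_z\vartheta_z}.$$
The matrix $X^0$ is the uniform average of $X'$ over $\zeta$, and $\|1_{B_0}X'\|_2^2\le\kappa'(B_0)$. By (5), the last term is therefore at most $(\sqrt{2M}+3)\sqrt{\kappa_z\vartheta_z}$. By Cauchy–Schwarz these terms sum to at most $6M^{-2}$. Hence
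$$\sum_{z\in B_0}\gamma_z\min(1,t_z)\ge\frac1{2M}-\frac1{4M}-\frac6{M^2}\ge\frac1{5M}\ge M^{-3}\kappa(B_0).$$
So some $z\in B_0$ has both $\gamma_z\ge M^{-3}\kappa_z>0$ and $t_z\ge M^{-3}$. Close this site.

For $x\ne y$, Jensen's formula gives two bounds on geometric means over the circle $|\zeta|=1$:

* that of $|S'_{xy}|$ is at least $|u_xu_y|$, the modulus of its leading coefficient;
* that of $|X'_{xy}|$ is at least $|X^0_{xy}|/2$, because $X^0_{xy}$ is the middle coefficient of the polynomial $\zeta X'_{xy}$ of degree at most two.

The uniform average of $|S'_{xy}X'_{xy}|$ is thus at least $|u_xu_yX^0_{xy}|/2$. That of $|X'_{xx}|$ is at least $|X^0_{xx}|$. It follows that $\max_\zeta(\Phi_1'+\Phi_2')\ge t_z/2$.

Now $\Phi_1'+\Phi_2'$ is the $\ell^1$ norm of a vector-valued trigonometric polynomial of degree at most two. By Lemma 7, it is at least $M^{-3}/4$ with probability at least $M^{-4}\kappa_z$. By (5), $\kappa'(B)\le M^{10}$. On this event Step 2 with $N=M^{10}$ gives $\mathcal V'\ge M^{-220}$.

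Lemma 6 with $\beta=M^{-4}$ and $v=M^{-220}$ proves the proposition. ∎

## 4. The conductance of an annulus tends to zero

### The initial network

We use $h(at)\le Ca^{-r}h(t)$ for $a,|t|\ge1$, and the following iteration lemma.

**Lemma 8.** *Let $d/r<s\le1$. There is $\epsilon_0>0$ such that, if $f\ge0$ is finitely supported on $\mathbb Z^d$ and*
$$f(j)\le a\,h(j-j_0)^s+\epsilon_0\sum_kh(j-k)^sf(k)\quad\text{for all }j,$$
*then $f(j)\le2a\,h(j-j_0)^s$.*

*Proof.* Since $sr>d$, we have $h^s*h^s\le Ch^s$. So the finite number $\max_jf(j)/h(j-j_0)^s$ is at most $a$ plus $C\epsilon_0$ times itself. ∎

**Lemma 9.** *There is an integer $\rho\le C\lambda^{-C}$ such that $|S^\Lambda_{xy}|\le C\,h((x-y)/\rho)$.*

*Proof.* Let $\psi=(K-i)^{-1}\delta_y$, $Z_j=\rho j+[0,\rho)^d$ and $f(j)=\|1_{Z_j}\psi\|$. Put $\chi_j=(1-\operatorname{dist}(\cdot,Z_j)/\rho)_+$. Then
$$f(j)\le\|(K-i)\chi_j\psi\|\le\chi_j(y)+\sum_k\big\|[K,\chi_j]1_{Z_k}\big\|\,f(k).$$
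The commutator involves only $T/\lambda$. Let $\theta=\min(1,(r-d)/2)$. For $|j-k|\le3$, Schur's test bounds its norm by
$$\lambda^{-1}\sum_nh(n)\min(1,|n|/\rho)\le C\lambda^{-1}\rho^{-\theta}.$$
For $|j-k|>3$, the norm is at most
$$C\lambda^{-1}\rho^dh\big(\rho(|j-k|-2)\big)\le C\lambda^{-1}\rho^{d-r}h(j-k).$$
Choose $\rho$ so that $\lambda^{-1}\rho^{-\theta}$ is a small constant, and apply Lemma 8 with $s=1$. ∎

Let $p=\min(r,d+1)$, so that $d<p<2r-d$. By Lemma 9, the initial network satisfies
$$\sum_yR^\Lambda_{xy}|x-y|^p\le D\quad\text{for all }x,\qquad\text{with }2\le D\le C\lambda^{-C}.\tag{9}$$

For disjoint sets $I,O$, always intersected with $\Lambda$, define the *conductance*
$$g(I,O)=\|S^{I\cup O}_{IO}\|_2^2 .$$
It equals $\mathcal E(1_I)$ in the state $S^{I\cup O}$. By Lemma 4(a), shrinking $I$ or $O$ does not increase its expectation.

**Proposition 10.** *Let $0<\epsilon\le1$. For every $v\in\mathbb Z^d$ and integer $L$,*
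$$\mathbb E\,g\big(Q_L(v),Q_{4L}(v)^c\big)\le\epsilon,$$
*provided $L\ge(D/\epsilon)^C$ if $d=1$, and $L\ge\exp((D/\epsilon)^C)$ if $d=2$.*

*Proof.* Take the centre to be $0$. Let $\mathcal A=Q_{4L}\setminus Q_L$ and $\phi_x=\min(L,(|x|-2L)_+)$. Start from $S^\Lambda$ and close only sites of $\mathcal A$. When all are closed, $\mathcal E(\phi)=L^2g$. Hence
$$L^2\,\mathbb Eg\le\mathbb E\mathcal E(\phi)\quad\text{after any strategy in }\mathcal A.\tag{10}$$
For $d=1$, the empty strategy and (9) give $\mathbb Eg\le CDL^{1-p}$, which suffices.

Let $d=2$, so that $2<p\le3$, and suppose $\mathbb Eg>\epsilon$. Call a quantity *polynomial* if it is at most $(D/\epsilon)^C$.

**Moments.** Define $\pi:\mathbb Z^2\to\mathbb R^3$ by
$$\pi(x)=\big(x\min(1,(5-|x|/L)_+),\ \min(|x|,4L)\big).$$
Let $\mathsf d(x,y)$ be the Euclidean distance between $\pi(x)$ and $\pi(y)$. The map $\pi$ is constant outside $Q_{5L}$, and
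$$|\phi_x-\phi_y|\le\mathsf d(x,y)\le C|x-y|,\qquad\mathsf d(x,y)\ge\min(|x-y|,\,4L-|x|).\tag{11}$$
Put $\mathcal M_q=\sum_{x,y}R_{xy}\mathsf d(x,y)^q$. After enlarging $D$ by a constant factor, the initial values of $\mathcal M_2$, $\mathcal M_p$ and $\gamma(\mathcal A)$ are at most $DL^2$. Since $\mathcal M_2=2\sum_i\mathcal E(\pi_i)$, we have $\mathbb E\mathcal M_2\le DL^2$ after any strategy.

We proceed in rounds at scales $\ell=1,2,4,\dots$. At the start of round $\ell$ we require
$$\mathbb E\gamma(\mathcal A)\le DL^2\ell^{-2},\qquad\mathbb E\mathcal M_p\le C_1DL^2\ell^{p-2},\qquad C_1=\frac{193}{2^{p-2}-1}.\tag{12}$$
This holds for $\ell=1$. A round consists of cube moves followed by cleaning.

**A cube move.** Let
$$k=\big\lceil((C_1+1)D/\epsilon)^{1/(p-2)}\big\rceil,\qquad b=k\ell,\qquad n=M^4,$$
where the polynomial integer $M\ge200$ is chosen below. Assume $nb<L/2$. Choose $v$ uniformly from $\{3L/2\le|v|\le7L/2\}$, independently of the past. Put $B_0=Q_b(v)$, and close all open sites of $B=Q_{nb}(v)\subset\mathcal A$.

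Suppose that (12) holds before the move, with $C_1+1$ in place of $C_1$. We apply Proposition 5 to the function $\phi/(2b)$.

By (10), the sum $\sum R_{xy}(\phi_x-\phi_y)^2$ has expectation at least $2\epsilon L^2$. Pairs with $\mathsf d>b$ contribute at most $b^{2-p}\mathbb E\mathcal M_p\le\epsilon L^2$. By (11), every other pair with $\phi_x\ne\phi_y$ has $|x-y|\le b$. Such a pair lies in $Q_b(v)$ for at least $b^2$ admissible centres $v$. Hence $\mathbb E\mathcal I\ge c\epsilon$.

For the second moment, take
$$\chi_v(x)=\frac{\phi_x-\phi_v}{2b}\,\min\big(1,(2-|x-v|/b)_+\big).$$
Then $|\chi_v|\le1$ and $\mathcal I\le2\mathcal E(\chi_v)$. This function is $2/b$-Lipschitz and is supported on $O(b^2)$ sites. By (9), its initial energy is at most $CD$ *at every scale $b$*; this uses $d=2$. Lemma 4(c) gives $\mathbb E\mathcal I^2\le CD^2$. By the Paley–Zygmund inequality,
$$\mathbb P(\mathcal I\ge c\epsilon)\ge4\delta,\qquad\delta=c(\epsilon/D)^2 .$$

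Averaging over $v$ and using (11) and (12), we also get
$$\mathbb E\kappa(B_0)\le CDk^2,\qquad\mathbb E\kappa(B)\le CDk^2n^2,\qquad\mathbb E\vartheta\le C\frac{b^2}{L^2}\,\frac{\mathbb E\mathcal M_2}{(n-1)^2b^2}\le\frac{CD}{n^2}.$$
Choose $M\ge\max(200,\,1/(c\epsilon),\,CDk^2/\delta)$. By Markov's inequality, all hypotheses of Proposition 5 hold with probability at least $\delta$. So the move lowers $\mathbb E\mathcal E(\phi)$ by at least $\delta M^{-231}\ell^2$.

By Lemma 4(b), the conditional expected increase of $\mathcal M_p$ is at most
$$\sum_{x,y\notin B}\delta R_{xy}\,\mathsf d(x,y)^p\le2^p\sum_{x\in B,\,y\notin B}R_{xy}\,\mathsf d(y,v)^p\le C\sum_{x\in B}\sum_yR_{xy}\big(\mathsf d(x,y)^p+(nb)^p\big).$$
The expectation of this is at most
$$C(nb/L)^2\big(\mathbb E\mathcal M_p+(nb)^p\,\mathbb E\gamma(\mathcal A)\big)\le CD(nk)^5\ell^p .$$

Thus there is a polynomial $\Theta\ge2$, independent of $\ell$, with the following property. If $L\ge\Theta\ell$, the move is defined, lowers $\mathbb E\mathcal E(\phi)$ by at least $\ell^2/\Theta$, and raises $\mathbb E\mathcal M_p$ by at most $\Theta\ell^p$.

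Perform $\lfloor L^2/(\Theta\ell^2)\rfloor$ moves. Together they raise $\mathbb E\mathcal M_p$ by at most $L^2\ell^{p-2}$, and they do not raise $\mathbb E\gamma(\mathcal A)$. So the assumption made before each move stays valid. They lower $\mathbb E\mathcal E(\phi)$ by at least $L^2/(2\Theta^2)$.

**Cleaning.** As long as some open $z\in\mathcal A$ satisfies
$$\sum_yR_{zy}\mathsf d(z,y)^2\le4\ell^2\gamma_z,$$
close such a site. At the end $4\ell^2\gamma(\mathcal A)\le\mathcal M_2$, which gives the first bound in (12) at scale $2\ell$.

For one such closing with $\gamma_z>0$, let $Y,Y'$ be independent with law $R_{z\cdot}/\gamma_z$. By (4), the expected increase of $\mathcal M_p$ is
$$\gamma_z\big(\mathbb E\,\mathsf d(Y,Y')^p-2\,\mathbb E\,\mathsf d(Y,z)^p\big)\le24\gamma_z(2\ell)^p .$$
Here we used $(t+t')^p\le t^p+t'^p+12(t^{p-1}t'+tt'^{p-1})$, together with $p-1\le2$ and $\mathbb E\,\mathsf d(Y,z)^2\le4\ell^2$.

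The same closing lowers $\gamma(\mathcal A)$ in expectation by at least $\gamma_z$. So cleaning raises $\mathbb E\mathcal M_p$ by at most $192DL^2\ell^{p-2}$ in total. Since $C_1+193=2^{p-2}C_1$, the second bound in (12) also holds at scale $2\ell$.

**Conclusion.** Initially $\mathcal E(\phi)\le DL^2$, so at most $2D\Theta^2$ rounds are possible. But a round can be performed whenever $L\ge\Theta\ell$. Hence $\mathbb Eg>\epsilon$ forces $L<\Theta\,2^{2D\Theta^2+1}$. ∎

## 5. From small conductance to decay

The next lemma is a fractional-moment form of the estimates in [AENSS, Lemma 3.1] and [O, §3].

**Lemma 11.** *Let $Y$ be a contraction, $Y_1,Y_2$ fixed matrices, and $W$ diagonal with independent uniform phases. For $0<s<1$,*
$$\mathbb E\|Y_1(W^{-1}-Y)^{-1}Y_2\|_2^s\le C\|Y_1\|_2^s\|Y_2\|_2^s .$$

*Proof.* Replace $W$ by $\zeta W$ and average over the uniform phase $\zeta$ only. The inverse becomes $\zeta(1-\zeta WY)^{-1}W$.

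For $a\ne0$, the function $f(\zeta)=\langle a,(1-\zeta WY)^{-1}a\rangle$ has positive real part in the disc, so $|f|^s\le\operatorname{Re}(f^s)/\cos(\pi s/2)$. The mean value property and Fatou's lemma give $\mathbb E_\zeta|f|^s\le C\|a\|^{2s}$. By polarization,
$$\mathbb E_\zeta|\langle a,(1-\zeta WY)^{-1}a'\rangle|^s\le C\|a\|^s\|a'\|^s.$$

Take $a=Y_1^*e$ and $a'=WY_2e'$, with independent standard complex Gaussian vectors $e,e'$. For any matrix $F$, the variable $|\langle e,Fe'\rangle|$ has second moment $\|F\|_2^2$ and fourth moment at most $4\|F\|_2^4$. By Hölder's inequality its $s$-th moment is at least $c\|F\|_2^s$. Averaging over $e,e'$ finishes the proof. ∎

**Proposition 12.** *With $s$ and $\xi$ as in Theorem 1, and $x\neq y$,*
$$\mathbb E|S^{\{x,y\}}_{xy}|^s\le C\,h((x-y)/\xi)^s.$$

*Proof.* Fix $y$. For $I\not\ni y$ let $\tau(I)=\mathbb E[g(I,\{y\})^{s/2}]$. Since $g(I,\{y\})=\gamma_y$ in the state $S^{I\cup\{y\}}$, we have $\tau\le1$. By Lemma 4(a) and Jensen's inequality, $\tau$ is increasing in $I$.

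It is also subadditive. Let $I=I_1\sqcup I_2$, and close $I_2$ with phases $\zeta W_{I_2}$. By (2), the $(I_1,y)$ block is a rational function of $\zeta$, holomorphic in the disc and bounded on the circle. Its value at $0$ is $S^{I\cup\{y\}}_{I_1y}$. Subharmonicity gives $\mathbb E\|S^{I\cup\{y\}}_{I_1y}\|^s\le\tau(I_1)$. The same holds for $I_2$, so $\tau(I)\le\tau(I_1)+\tau(I_2)$.

Let $\epsilon$ be a small constant, and let $L\ge\rho$ satisfy Proposition 10. Put
$$Z_j=\big((Lj+[0,L)^d)\cap\Lambda\big)\setminus\{y\},\qquad f(j)=\tau(Z_j).$$
Let $j_0$ index the tile containing $y$. Fix $j$ with $|j-j_0|\ge6$, and set $I=Z_j$ and $\Omega=\bigcup_{|k-j|\le5}Z_k$.

Let $\tilde S$ be obtained from $S^\Lambda$ by closing $\Omega\setminus I$. It depends only on the phases in $\Omega\setminus I$. Now close $Z=\Lambda\setminus(\Omega\cup\{y\})$. By (2),
$$S^{I\cup\{y\}}_{Iy}=\tilde S_{Iy}+\sum_{|k-j|\ge6}\tilde S_{IZ_k}F_{Z_k},\qquad F=(W_Z^{-1}-\tilde S_{ZZ})^{-1}\tilde S_{Zy}.$$
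Eliminating the coordinates in $Z\setminus Z_k$ and using (2) again gives
$$F_{Z_k}=(W_{Z_k}^{-1}-S^{(k)}_{Z_kZ_k})^{-1}S^{(k)}_{Z_ky},\qquad S^{(k)}=S^{I\cup Z_k\cup\{y\}}.$$
Neither $\tilde S$ nor $S^{(k)}$ depends on the phases in $Z_k$. By Lemma 11,
$$\mathbb E\|\tilde S_{IZ_k}F_{Z_k}\|^s\le C\,\mathbb E\big[\|\tilde S_{IZ_k}\|_2^s\;g(I\cup Z_k,\{y\})^{s/2}\big].$$

Average next over the phases in $\Omega\setminus I$. By Lemma 4(a), this average of $g(I\cup Z_k,\{y\})$ is at most $g(\Omega\cup Z_k,\{y\})$. The Cauchy–Schwarz and Jensen inequalities, followed by subadditivity, give
$$f(j)\le\big(\mathbb E\|\tilde S_{Iy}\|^2\big)^{s/2}+C\sum_{|k-j|\ge6}\big(\mathbb E\|\tilde S_{IZ_k}\|_2^2\big)^{s/2}\Big(f(k)+\sum_{|l-j|\le5}f(l)\Big).\tag{13}$$

For $|k-j|=6$, Proposition 10 gives
$$\mathbb E\|\tilde S_{IZ_k}\|_2^2\le\mathbb E\,g(I,\Omega^c)\le\epsilon .$$
For $|k-j|\ge7$, Lemmas 4(b) and 9 give
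$$\mathbb E\|\tilde S_{IZ_k}\|_2^2\le\|S^\Lambda_{\Omega Z_k}\|_2^2\le C\rho^{2r}L^{2d-2r}h(j-k)^2 .$$
The same bounds hold with $\{y\}$ and $j_0$ in place of $Z_k$ and $k$. Therefore
$$f(j)\le Ch(j-j_0)^s+C\big(\epsilon+\rho^{2r}L^{2d-2r}\big)^{s/2}\sum_kh(j-k)^sf(k),$$
provided $\rho^{2r}L^{2d-2r}\le1$. This also holds for $|j-j_0|\le5$, because $f\le1$.

Since $r>d$, we can choose $\epsilon=\epsilon(r,m,s)$ and then $L\le\xi$ so that Lemma 8 applies. It gives $f(j)\le Ch(j-j_0)^s$. Finally, $\tau(\{x\})\le f(j)$ for $x\in Z_j$. ∎

## 6. Proof of Theorem 1 and Corollary 2

**Green function.** For $z\in A$,
$$G^{A\setminus\{z\}}_{xz}=\frac{G^A_{xz}}{1+(\omega_z+i)G^A_{zz}},\qquad|1+(\omega_z+i)G^A_{zz}|\ge\tfrac12|w_z^{-1}-S^A_{zz}|.$$
By the scalar case of Lemma 11, closing $z$ multiplies the $s$-th moment of this entry by at most $C$. Closing $y$ and then $x$, we obtain from Proposition 12
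$$\mathbb E|G^{\{x\}}_{xy}|^s+\mathbb E|G^{\emptyset}_{xy}|^s\le C\,h((x-y)/\xi)^s.\tag{14}$$
For $x=y$, use $|G^{\{x\}}_{xx}|\le1$ instead. Since $G^\emptyset=\lambda(H_\Lambda-E)^{-1}$, this proves the first bound in (1).

**Correlator.** Let $\mu_x$ be the spectral measure of $H_\Lambda$ at $\delta_x$. Averaging its Stieltjes transform over $\omega_x$ amounts to setting $\omega_x=-i$. Hence
$$\mathbb E_{\omega_x}\mu_x(dE)=\frac{\operatorname{Im}G^{\{x\}}_{xx}}{\pi\lambda}\,dE=\frac{|G^{\{x\}}_{xx}|^2}{\pi\lambda}\,dE.\tag{15}$$
In particular, $\mu_x$ almost surely gives no mass to the spectrum of $H_{\Lambda\setminus\{x\}}$.

Outside that finite set, the eigenprojections $\Pi_E$ of $H_\Lambda$ satisfy $\Pi_E(y,x)=\varphi_{xy}(E)\,\Pi_E(x,x)$ for $y\ne x$, where
$$\varphi_{xy}(E)=-\sum_{x'\ne x}(H_{\Lambda\setminus\{x\}}-E)^{-1}(y,x')\,T_{x'x}=G^{\{x\}}_{xy}\big/G^{\{x\}}_{xx}.\tag{16}$$
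This function does not depend on $\omega_x$. Put $\varphi_{xx}=1$.

Since $|\Pi_E(x,y)|\le\max(\Pi_E(x,x),\Pi_E(y,y))$, one of $|\varphi_{xy}|$, $|\varphi_{yx}|$ is at most 1 whenever $\Pi_E(x,y)\ne0$. Therefore
$$\sum_{E\in J}|\Pi_E(x,y)|\le\int_J|\varphi_{xy}|^s\,d\mu_x+\int_J|\varphi_{yx}|^s\,d\mu_y.\tag{17}$$
By (14)–(16) and $|G^{\{x\}}_{xx}|\le1$, the expectation of (17) is at most $C\lambda^{-1}|J|\,h((x-y)/\xi)^s$.

Finitely supported vectors form a core for $H$, so $H_\Lambda\to H$ in the strong resolvent sense as $\Lambda\uparrow\mathbb Z^d$. The correlator $\Gamma_J(x,y)$ is the total variation on $J$ of the spectral measure associated with $\delta_x,\delta_y$. On open sets, total variation is lower semicontinuous under weak convergence. Fatou's lemma gives the second bound in (1). ∎

**Corollary 2.** Given $q<r-d$, choose $s<1$ with $sr>d+q$. Then $\mathbb E\sum_y(1+|y|)^q\,\Gamma_J(x,y)<\infty$. Since $\Gamma_J\le1$, the moment bound follows.

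The orbit $e^{-itH}1_J(H)\delta_x$ is dominated by the summable function $\Gamma_J(x,\cdot)$, so it is precompact. By the RAGE theorem it lies in the pure point subspace. Taking all $x$ and $J=(-n,n)$ shows that the spectrum is pure point.

Each eigenspace is spanned by the vectors $1_{\{E\}}(H)\delta_x$, and these are dominated by $\Gamma_J(x,\cdot)$ for $J\ni E$. Gram–Schmidt orthogonalization gives the required basis. If $m>0$, the same argument works with the weight $e^{sm|y|/\xi}$. ∎

## 7. Proof of Theorem 3

We use the finite-volume argument of [ASFH]. Work with $\lambda^{-1}T+V$, and let $G_\Lambda$ be its resolvent in $\Lambda$ at a real energy. Two standard facts hold for independent potentials with densities bounded by $b$ (see [AM, AW]):

* for $0<t<1$, the average of $|G_\Lambda(x,y)|^t$ over $V_x,V_y$ is at most $C_tb^t$;
* the average of $\mu_x(dE)$ over $V_x$ is at most $b\,dE$.

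Densities $\varrho_0$ obtained by convolving an element of $\mathcal P_b$ with a Cauchy density are dense in $\mathcal P_b$. Fix one. Condition on the non-Cauchy summand and apply Theorem 1 with $r=7$, $m=1$, $s=1/3$. This gives
$$\mathbb E_{\varrho_0}|G_\Lambda(x,y)|^{1/3}\le Ce^{-c|x-y|},$$
uniformly in $\Lambda$, the energy and $\lambda\ge\lambda_0$.

Let $\varrho\in\mathcal P_b$ and $B=\Lambda\cap Q_L(x)$. Couple the two potentials optimally, and use Cauchy–Schwarz and the first fact with $t=2/3$. We get
$$\mathbb E_\varrho|G_B(x,u)|^{1/3}\le Ce^{-c|x-u|}+CL\|\varrho-\varrho_0\|_1^{1/2}.$$

Let $R$ be the range of $T$, and let $B^+=\Lambda\cap Q_{L+R}(x)$. For $y\notin B^+$, two resolvent expansions give
$$G_\Lambda(x,y)=\lambda^{-2}\sum G_B(x,u)\,T_{uu'}\,G_\Lambda(u',v)\,T_{vv'}\,G_{\Lambda\setminus B^+}(v',y).$$
There are at most $CL^2$ terms. In each, $|u-x|>L-R$, $u',v\in B^+\setminus B$, and $|v'-x|\le L+2R$.

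Average first over $V_{u'}$ and $V_v$. The two outer Green functions do not depend on these variables and are independent of each other. So $F(n)=\sup_{\Lambda,\,|x-y|\ge n}\mathbb E_\varrho|G_\Lambda(x,y)|^{1/3}$ satisfies
$$F(n+L+2R)\le CL^2\big(e^{-cL}+L\|\varrho-\varrho_0\|_1^{1/2}\big)F(n),\qquad F(0)\le C.$$
For a large $L$ and all $\varrho$ in a neighbourhood of $\varrho_0$, the factor is at most $1/2$. Thus $F$ decays exponentially, uniformly in the energy.

By the first formula in (16), $\mathbb E|\varphi_{xy}|^{1/3}$ decays exponentially too. Inequality (17), the second fact and the limit $\Lambda\uparrow\mathbb Z^d$ give the bound on $\Gamma_J$.

The union of these neighbourhoods is open and dense. Taking $\lambda_0=1/n$ and applying Baire's theorem proves the last assertion. ∎
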